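\documentclass[a4paper,12pt]{article}

\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\dd}{\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\br}{\mathsf b}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\title{Event chains mix the free field in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Event-chain Monte Carlo is a kinetic sampler that moves one coordinate at a time and has one jump mechanism per pair interaction. Simulations at equilibrium suggest that it removes the critical slowing down of the Gaussian free field. This paper proves such a statement from a cold start, in total variation. We consider event chains with heavy-tailed durations, an additional symmetric jump rate, and a floor and a ceiling at polylogarithmic height. On a box of $\Z^d$ with $N$ sites, $d\geqslant 2$, they reach the free field from any configuration between these walls after $N\,\mathrm{polylog}\,N$ local events. The diffusive and ballistic orders are respectively $N^{1+2/d}$ and $N^{1+1/d}$. On a general network the cost is, up to logarithms, $N$ times the largest variance of a height. The proof goes through a contraction of the relative entropy.
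\end{abstract}

\section{Introduction}

The Gaussian free field on the box $\{1,\dots,n\}^d$, which has $N=n^d$ sites, is the random height function $\varphi$ with zero boundary values and energy $\frac1{4d}\sum_{\{x,y\}}(\varphi_x-\varphi_y)^2$, where the sum runs over edges. Event-chain Monte Carlo \cite{BKW,PdW,MKK} samples it by means of an active site $x$ and a direction $\sigma\in\{-1,1\}$. Away from the boundary, the motion is
\[\frac{\dd\varphi}{\dd t}\ =\ \sigma e_x\,,\qquad x\rightarrow y\quad\text{at rate }\ \frac1{2d}\big(\sigma(\varphi_x-\varphi_y)\big)_+\quad\text{for each neighbour $y$ of $x$}\,.\]
After some time the trajectory, called a chain, is stopped, and a new one is started from a uniformly chosen site. This is a velocity jump process whose rates are factorized over the pair interactions, of the kind discussed by Monmarch\'e in \cite{Kinetic}. The active site performs a ``true'' self-avoiding walk \cite{HTV,Maggs}.

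Kinetic samplers are usually motivated by their ballistic behaviour \cite{DHN,BFR,Kinetic}. For the free field, the single-site Gibbs sampler is diffusive: it relaxes in about $n^2$ sweeps of $N$ updates (see \cite{GG} for its exact mixing time when $d=2$). The kinetic Langevin diffusion and randomized Hamiltonian Monte Carlo relax in a time of order $n$ \cite{CLW,LuWang}. For lifts of the overdamped Langevin diffusion, which include the Zig-Zag and Bouncy Particle samplers, this order cannot be improved \cite{ELlifts}, and a unit of time costs at least a sweep.

Event chains are expected to do much better. Lei and Krauth \cite{LeiKrauth} argued, with numerical support, that their equilibrium correlation time is of order one sweep for $d\geqslant3$ and $\sqrt{\log n}$ sweeps for $d=2$. They also stressed that this says little about the time needed to \emph{reach} equilibrium. On the rigorous side, the closest result is due to Eberle and L\"orler \cite{ELecmc}. It concerns the cycle of length $n$ with uniform restarts, and places the $L^2$ relaxation time between the orders $n^{3/2}$ and $n^2$. In any dimension, an $L^2$ estimate is of limited use from a cold start, since it loses the logarithm of the initial $\chi^2$ divergence, which is of order $N$. Entropy estimates avoid this loss. They have been obtained for the Langevin diffusion \cite{Lu} and studied for piecewise deterministic samplers \cite{MW,LuLuo}, at rates that are at best ballistic.

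The main result of this paper, Theorem~\ref{thm:mixing}, is a bound on the mixing time of an event-chain sampler for the free field on an arbitrary network with $N$ vertices. Let $R$ be the largest variance of a height, for conductances normalized as in Section~\ref{sec:target}. Then the sampler is within $\varepsilon$ of the free field in total variation after
\begin{equation}\label{eq:headline}
\mathcal O\big(NR\,\log^7(NR/\varepsilon)\big)
\end{equation}
events on average, with a universal constant. An event reads at most two heights. On the box, $R$ is bounded for $d\geqslant3$ and is of order $\log n$ for $d=2$. Hence a polylogarithmic number of sweeps is enough, which is optimal up to the power of the logarithm because every site has to be moved. We are not aware of an earlier mixing bound below the ballistic order for a dynamics that moves one height at a time.

Our sampler differs in three ways from the basic one described above. A symmetric term is added to the jump rates. The durations of the chains are random and heavy-tailed. Finally, the heights are reflected at $\pm M$, where $M$ is $\sqrt R$ times a power of $\log(NR/\varepsilon)$. The bound \eqref{eq:headline} holds from every initial configuration between these walls, for instance the flat one, and the distance is measured to the \emph{unconstrained} field. Gaussian fields can of course be sampled quickly by non-local methods, such as Fourier transforms or multigrid moves \cite{GoodmanSokal}. Our point is that a local kinetic process, which never computes a Green function, achieves the same order.

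The mechanism is the following. A random walk killed at rate $s$ has Green function $(A+s)^{-1}$, where $A$ is the Laplacian. This matrix is also the covariance of the free field conditionally on a Gaussian observation of precision $s$. We split the relative entropy according to the precision, and show that the part with precision $s$ is dissipated by chains with about $1/s$ jumps. The splitting is the one used in stochastic localization \cite{Eldan,ChenEldan,Verdu} and in multi-scale log-Sobolev inequalities \cite{BB}. The use of a test function that is odd in the velocity comes from hypocoercivity \cite{DMS}, and the idea of building it from a displacement between the current law and the target, in order to control the entropy, is due to Lu \cite{Lu}.

Section~\ref{sec:walk} defines the sampler and computes its entropy dissipation. The test functions are constructed in Section~\ref{sec:test}. They are used in Section~\ref{sec:long} to prove that the entropy contracts (Theorem~\ref{thm:entropy}). Section~\ref{sec:cost} deduces the mixing time and the number of events, and ends with examples and open questions.

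\bigskip

\noindent\textbf{Notations.} For $k\in\R^V$ we write $k_x$ or $k(x)$ for the coordinates, $|k|$ and $\|k\|_\infty$ for the Euclidean and supremum norms, $\na_{xy}k=k_x-k_y$, and $k_{-x}=(k_y)_{y\neq x}$. The canonical basis is $(e_x)_{x\in V}$, and $\partial_x$ is the derivative with respect to $\varphi_x$. The relative entropy is $\mathcal H(\nu|\mu)$. We set $\Psi(a)=a\log a$ and
\[\br(a,b)\ =\ \Psi(a)-\Psi(b)-\Psi'(b)(a-b)\ \geqslant\ (\sqrt a-\sqrt b)^2\,.\]
The letter $C$ stands for universal constants, and $a\lesssim b$ means $a\leqslant Cb$.

\section{The event-chain walk}\label{sec:walk}

\subsection{The target measure}\label{sec:target}

Let $V$ be a set with $N$ elements. Consider conductances $c_{xy}=c_{yx}\geqslant0$, with $c_{xx}=0$, and conductances to the boundary $\kappa_x\geqslant0$. Set
\[(A\varphi)_x\ =\ \sum_{y}c_{xy}\na_{xy}\varphi+\kappa_x\varphi_x\,.\]
We suppose that $A$ is invertible and, after a rescaling of the heights, that $A_{xx}\leqslant1$ for all $x$. Then $\|A\varphi\|_\infty\leqslant2\|\varphi\|_\infty$ and the spectrum of $A$ lies in $(0,2]$. The free field is the centred Gaussian law $\pi$ with covariance $A^{-1}$, and
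\[R\ =\ \max_{x}\,(A^{-1})_{xx}\ \geqslant\ 1\,.\]
Fix $M\geqslant\max(4,\sqrt R)$. Let $\B=[-M,M]^V$ and $\pi_M=\pi(\cdot\,|\,\B)$, and write $\mathcal H(\nu)=\mathcal H(\nu|\pi_M)$.

For $s>0$, let $G_s=(A+s)^{-1}$. The symmetric matrix $S=sG_s$ has non-negative entries, and its row sums are at most one. Moreover,
\begin{equation}\label{eq:S}
0\leqslant S\leqslant \mathrm{Id}\,,\qquad AS=s(\mathrm{Id}-S)\,,\qquad S_{xy}\leqslant sR\quad\text{for all }x,y\,,
\end{equation}
where the last bound follows from $0\leqslant G_s\leqslant A^{-1}$.

\subsection{Definition}

Fix an integer $J\geqslant1$. For $j\in\{0,\dots,J\}$ set $s_j=2^{4-j}$ and $\beta_j=Ms_j$, and let $\bar\beta=\sum_j\beta_j\in[16M,32M]$. The state of a chain is $(x,\sigma,j,\varphi)$, where $x\in V$, $\sigma=\pm1$, $\varphi\in\B$, and $j$ is called the label. Given $\varphi$, a chain is started with $x$ and $\sigma$ uniform and with label $j$ with probability $\beta_j/\bar\beta$, independently. It follows the flow $\dot\varphi=\sigma e_x$ between the following events.
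\begin{itemize}
\item At rate $c_{xy}\big(M+(\sigma\na_{xy}\varphi)_+\big)$, the active site jumps from $x$ to $y$.
\item At rate $\kappa_x\big(M+(\sigma\varphi_x)_+\big)$, the direction $\sigma$ is reversed.
\item At rate $\beta_j$, the chain ends.
\item When $\sigma\varphi_x=M$, the direction is reversed and a new label is drawn uniformly in $\{0,\dots,J\}$. We call this a bounce.
\end{itemize}
The first three kinds will be called Poisson events. Their total rate is at most $19M$, so they can be simulated by thinning a homogeneous Poisson process. We denote by $T$ the duration of the chain and by $K=K_J$ the Markov kernel on $\B$ that maps its initial configuration to its final one.

\subsection{Equilibrium}

For a function $F$ of $(x,\sigma,j,\varphi)$, let $F^\flat$ be obtained by changing $\sigma$ into $-\sigma$, and let $F_y=F(y,\sigma,j,\varphi)$. We view $\beta=\beta_j$ as such a function. Say that $F$ is regular if it is bounded, measurable, and uniformly Lipschitz with respect to the active coordinate $\varphi_x$. For such an $F$, set
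\[\cL F\ =\ \sigma\partial_xF+\sum_yc_{xy}\big(M+(\sigma\na_{xy}\varphi)_+\big)(F_y-F)+\kappa_x\big(M+(\sigma\varphi_x)_+\big)(F^\flat-F)\]
and $\cL^*F=(\cL F^\flat)^\flat$. For $\tau=\pm1$, let $\Sigma_{x,\tau}$ be the measure on the face $\{\varphi_x=\tau M\}$ of $\B$ whose density with respect to $\dd\varphi_{-x}$ is the Lebesgue density of $\pi_M$. Define
\[\la F\ra=\frac12\sum_{x,\sigma,j}\int F\,\dd\pi_M\,,\qquad \la F\ra_\partial=\frac12\sum_{x,\tau,j}\int\big(F(x,\tau,j,\cdot)-F(x,-\tau,j,\cdot)\big)\,\dd\Sigma_{x,\tau}\,.\]
For regular $F$ and $F'$,
\begin{equation}\label{eq:green}
\la F'\cL F\ra\ =\ \la F\cL^*F'\ra+\la FF'\ra_\partial\,.
\end{equation}
Indeed, integrating by parts in $\varphi_x$ gives the boundary term and the additional term $\la\sigma(A\varphi)_xFF'\ra$. The latter is cancelled by the summation by parts of the jump terms, since $(a)_+-(-a)_+=a$.

For a bounded measurable $\psi$, let $\cR\psi$ be the expectation of the integral of $\psi$ along a chain, as a function of its initial state. Conditioning on the first event shows that $F=\cR\psi$ is regular, that $(\beta-\cL)F=\psi$ almost everywhere on each line in the active direction, and that
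\begin{equation}\label{eq:bc}
F(x,\tau,j,\varphi)\ =\ \frac1{J+1}\sum_{i=0}^JF(x,-\tau,i,\varphi)\qquad\text{if }\varphi_x=\tau M\,.
\end{equation}
If $\rho$ is a bounded function of $\varphi$, then $u=\cR(\beta\rho)$ is the expectation of $\rho$ at the end of the chain, so that
\begin{equation}\label{eq:u}
\cL u\ =\ \beta(u-\rho)\,,\qquad K\rho\ =\ \frac1{2N\bar\beta}\sum_{x,\sigma,j}\beta_j\,u(x,\sigma,j,\cdot)\,.
\end{equation}

\begin{prop}\label{prop:rev}
The kernel $K$ is reversible with respect to $\pi_M$. If the initial configuration has law $\rho\pi_M$ with $\rho$ bounded, then $\E(T)=\la u\ra/(N\bar\beta)$.
\end{prop}

\begin{proof}
If $F$ and $F'$ both satisfy \eqref{eq:bc}, then $\la FF'^\flat\ra_\partial=0$. Thus \eqref{eq:green} gives $\la\psi'^\flat\,\cR\psi\ra=\la\psi^\flat\,\cR\psi'\ra$ for all bounded $\psi,\psi'$. The choice $\psi=\beta\rho$, $\psi'=\beta\rho'$ is the symmetry of $K$ in $L^2(\pi_M)$. The choice $\psi=\beta\rho$, $\psi'=1$ gives the second claim, since $N\bar\beta\,\E(T)=\la\beta\rho\,\cR1\ra$.
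\end{proof}

In particular, at equilibrium a chain has mean duration $(J+1)/\bar\beta$.

\subsection{Entropy dissipation}

From here to the end of Section~\ref{sec:small}, $\nu=\rho\pi_M$ is a probability measure whose density $\rho$ is bounded above and away from zero. We set
\[u=\cR(\beta\rho)\,,\qquad g=\sqrt u-\sqrt\rho\,,\qquad \Delta=\mathcal H(\nu)-\mathcal H(\nu K)\,.\]
On the face $\{\varphi_x=\tau M\}$, write $v_j=u(x,-\tau,j,\cdot)$ and let $\bar v$ be the average of $v_0,\dots,v_J$. By \eqref{eq:bc}, $u(x,\tau,j,\cdot)=\bar v$ there. With $\cG(g)=\sum_yc_{xy}(g_y-g)^2+\kappa_x(g^\flat-g)^2$, define the dissipation and the flux at the walls by
\[\cD=\la\beta g^2\ra+M\la\cG(g)\ra+\sum_{x,\tau,j}\int\big(\sqrt{v_j}-\sqrt{\bar v}\big)^2\dd\Sigma_{x,\tau}\,,\qquad \cW=\sum_{x,\tau}\int\bar v\,\dd\Sigma_{x,\tau}\,.\]

\begin{prop}\label{prop:diss}
We have $\cD\leqslant2N\bar\beta\Delta\leqslant64NM\Delta$.
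\end{prop}

\begin{proof}
By the chain rule and \eqref{eq:u},
\begin{align*}
\cL\Psi(u)\ &\geqslant\ \Psi'(u)\cL u+M\sum_yc_{xy}\br(u_y,u)+M\kappa_x\br(u^\flat,u)\\
&\geqslant\ \beta\big(\Psi(u)-\Psi(\rho)+\br(\rho,u)\big)+M\cG(g)\,.
\end{align*}
On the other hand, \eqref{eq:green} with $F'=1$ gives
\[\la\cL\Psi(u)\ra\ =\ \la\Psi(u)\ra_\partial\ =\ -\frac12\sum_{x,\tau,j}\int\br(v_j,\bar v)\,\dd\Sigma_{x,\tau}\,.\]
Hence $\cD\leqslant2\la\beta(\Psi(\rho)-\Psi(u))\ra$. By reversibility, $\nu K$ has density $K\rho$. Jensen's inequality and \eqref{eq:u} then give $N\bar\beta\,\mathcal H(\nu K)\leqslant\la\beta\Psi(u)\ra$, while $N\bar\beta\,\mathcal H(\nu)=\la\beta\Psi(\rho)\ra$.
\end{proof}

\section{Multi-scale test fields}\label{sec:test}

This section does not involve the dynamics. All the error terms will be bounded by multiples of
\[\omega\ =\ NM^2\Big(2^{-J}+Ne^{-M^2/(64RJ^2)}\Big)\,.\]

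\subsection{Gaussian observations}

Let $\varphi\sim\nu$, let $(B_s)_{s\geqslant0}$ be an independent Brownian motion in $\R^V$, and set $Y_s=s\varphi+B_s$. Conditionally on $(Y_r)_{r\leqslant s}$, the law of $\varphi$ is $\nu_{s,Y_s}$, where
\[\nu_{s,y}(\dd\varphi)\ \propto\ e^{y\cdot\varphi-s|\varphi|^2/2}\,\nu(\dd\varphi)\,.\]
Let $m_s(y)$ be the mean of $\nu_{s,y}$. It belongs to $\B$. Its Jacobian is the covariance matrix of $\nu_{s,y}$, whose entries are bounded by $M^2$. The analogous measure $\pi_{s,y}$ is Gaussian with mean $G_sy$ and covariance $G_s$. Set
\[\xi_s(y)=m_s(y)-G_sy\,,\qquad \eta_s=(A+s)\,\xi_s(Y_s)=\E\big(A\varphi-B_s\,\big|\,(Y_r)_{r\leqslant s}\big)\,.\]
The last expression shows that $(\eta_s)$ is a martingale. Finally, let
\[I_j=s_j\,\E|\xi_{s_j}(Y_{s_j})|^2\,,\qquad I=\sum_{j<J}I_j\,,\qquad \cM=\E\,\mathcal H\big(\nu_{M^2,Y_{M^2}}\,\big|\,\pi_{M^2,Y_{M^2}}\big)\,.\]

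\begin{prop}\label{prop:split}
We have $\mathcal H(\nu)\leqslant I+M^2\cM+C\omega$.
\end{prop}

\begin{proof}
Let $h(s)$ be the relative entropy of the law of $Y_s$ with respect to the law it would have if $\varphi\sim\pi$. In its own filtration, $Y$ is a Brownian motion with drift $m_s(Y_s)$ in the first case and $G_sY_s$ in the second. Since $Y_s$ is a sufficient statistic, Girsanov's theorem gives the classical formula \cite{Verdu}
\[h(s)\ =\ \frac12\int_0^s\E|\xi_r(Y_r)|^2\,\dd r\ =\ \frac12\int_0^s\E|G_r\eta_r|^2\,\dd r\,.\]
By the chain rule, $h(s)\leqslant\mathcal H(\nu|\pi)$ for all $s$, and $\mathcal H(\nu|\pi)=h(M^2)+\cM$. We bound $h(M^2)$ in three ranges.

First, $\E|G_rY_r|^2\leqslant NM^2+r\,\mathrm{Tr}\,G_r^2\leqslant2NM^2$ by \eqref{eq:S}, so that $h(s_J)\leqslant3s_JNM^2\lesssim\omega$.

Second, for $r\in[s_{j+1},s_j]$, the martingale property gives
\[\E|G_r\eta_r|^2\ \leqslant\ 4\,\E|G_{s_j}\eta_r|^2\ \leqslant\ 4\,\E|G_{s_j}\eta_{s_j}|^2\,.\]
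Thus $h(s_j)-h(s_{j+1})\leqslant I_j$, and $h(16)-h(s_J)\leqslant I$.

Third, $(r+2)^{-1}\leqslant G_r\leqslant r^{-1}$ and $\E|\eta_r|^2$ is non-decreasing, so that
\[h(M^2)-h(16)\ \leqslant\ \frac{\E|\eta_{M^2}|^2}{32}\,,\qquad \cM\ \geqslant\ \frac12\int_{M^2}^\infty\E|G_r\eta_r|^2\,\dd r\ \geqslant\ \frac{\E|\eta_{M^2}|^2}{2(M^2+2)}\,.\]
Hence $h(M^2)-h(16)+\cM\leqslant M^2\cM$. It remains to note that $\mathcal H(\nu)\leqslant\mathcal H(\nu|\pi)$.
\end{proof}

\subsection{Construction}

For a Lipschitz vector field $k:\B\rightarrow\R^V$, set
\begin{gather*}
\delta k\ =\ \varphi\cdot Ak-\sum_x\partial_xk(x)\,,\\
\cN_s(k)\ =\ \int\Big(s|k|^2+\frac{|Ak|^2}s+\frac1{sM^2}\sum_x(\partial_xk(x))^2\Big)\dd\nu\,.
\end{gather*}

\begin{prop}\label{prop:fields}
There exist Lipschitz vector fields $k_0,\dots,k_J$ on $\B$ such that, everywhere on $\B$ (almost everywhere on lines for the derivatives),
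\begin{equation}\label{eq:sup}
\|k_j\|_\infty\leqslant4M\,,\qquad\|Ak_j\|_\infty\lesssim s_jM\,,\qquad|\partial_xk_j(x)|\lesssim s_jM^2\,,
\end{equation}
\begin{equation}\label{eq:out}
\Big\|\sum_jk_j(\varphi)-\varphi\Big\|_\infty\ \leqslant\ \frac M2\,,
\end{equation}
and such that
\begin{equation}\label{eq:L2}
\sum_j\int\delta k_j\,\dd\nu\ \geqslant\ \frac I2-C\omega\,,\qquad\sum_j\cN_{s_j}(k_j)\ \lesssim\ I+\omega\,.
\end{equation}
\end{prop}

\begin{proof}
Write $S_j=s_jG_{s_j}$. Fix $j<J$, let $s=s_j$, and define
\[\bar\xi(\varphi)=\E\,\xi_s(s\varphi+B_s)\,,\qquad \tilde k_j=S_{j+1}\bar\xi\,,\qquad r_j(\varphi)=S_{j+1}\big(\E\,m_s(s\varphi+B_s)-\varphi\big)\,,\]
where the expectations are taken over $B_s$ only. Since $s_j=2s_{j+1}$, the resolvent identity reads $S_{j+1}(\mathrm{Id}-S_j)=S_j-S_{j+1}$. Therefore
\[\tilde k_j\ =\ (S_j-S_{j+1})\varphi+r_j\,.\]
Let $\chi(a)=\min(1,(2-a)_+)$ and $\ell=M/(8J)$. Our fields are
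\[k_j=(S_j-S_{j+1})\varphi+\chi\big(\|r_j\|_\infty/\ell\big)\,r_j\quad\text{for }j<J\,,\qquad k_J=S_J\varphi\,.\]

\emph{Pointwise bounds.} From \eqref{eq:S} and the bounds on $m_s$ and on its Jacobian,
\[\|r_j\|_\infty\leqslant2M\,,\qquad\|Ar_j\|_\infty\leqslant2sM\,,\qquad\|\partial_xr_j\|_\infty\leqslant sM^2+sR\leqslant2sM^2\,.\]
The derivative of the cut-off in the direction $e_x$ is at most $2sM^2/\ell$, and it vanishes unless $\|r_j\|_\infty\leqslant2\ell$. Together with \eqref{eq:S}, this proves \eqref{eq:sup} for all the $k_j$, and also for the $\tilde k_j$. The linear parts of the $k_j$ add up to $S_0\varphi$, and $\|\varphi-S_0\varphi\|_\infty=\|S_0A\varphi\|_\infty/16\leqslant M/8$. The other parts contribute at most $2J\ell=M/4$. This proves \eqref{eq:out}.

\emph{Integrals for $\tilde k_j$.} By Gaussian integration by parts, the Jacobian of $\bar\xi$ is the matrix $D\bar\xi=\E\big(\xi_s(s\varphi+B_s)B_s^{\top}\big)$. Consequently,
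\[\int\delta\tilde k_j\,\dd\nu=\E\big((A\varphi-B_s)\cdot S_{j+1}\xi_s(Y_s)\big)=\E\big(\xi_s(Y_s)\cdot(A+s)S_{j+1}\xi_s(Y_s)\big)\geqslant\frac{I_j}2\,,\]
where we conditioned on $Y_s$ and used $(A+s)S_{j+1}\geqslant s_{j+1}$. Next, $|\tilde k_j|\leqslant|\bar\xi|$, $|A\tilde k_j|\leqslant s|\bar\xi|$ and $s\int|\bar\xi|^2\dd\nu\leqslant I_j$. The coordinates of $B_s/\sqrt s$ are orthonormal, so Bessel's inequality bounds the Hilbert--Schmidt norm of the Jacobian:
\[\int\|D\bar\xi\|_{HS}^2\,\dd\nu\ \leqslant\ s\,\E|\xi_s(Y_s)|^2\ =\ I_j\,.\]
By the Cauchy--Schwarz inequality and \eqref{eq:S},
\[\sum_x(\partial_x\tilde k_j(x))^2\ \leqslant\ \max_x(S_{j+1}^2)_{xx}\,\|D\bar\xi\|_{HS}^2\ \leqslant\ sR\,\|D\bar\xi\|_{HS}^2\,.\]
Since $R\leqslant M^2$, we obtain $\cN_s(\tilde k_j)\leqslant3I_j$.

\emph{Effect of the cut-off.} We have $m_s(Y_s)=Y_s/s-\E(B_s|Y_s)/s$ and $\E(Y_s/s\,|\,\varphi)=\varphi$. Hence, for $\varphi\sim\nu$,
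\[r_j(\varphi)\ =\ -\E\big(\E(\zeta\,|\,Y_s)\,\big|\,\varphi\big)\,,\qquad\zeta=S_{j+1}B_s/s\,.\]
Each coordinate of $\zeta$ is a centred Gaussian variable with variance $(S_{j+1}^2)_{xx}/s\leqslant R/2$. By Jensen's inequality, $\int e^{\theta r_j(x)}\dd\nu\leqslant e^{\theta^2R/4}$ for all $\theta\in\R$, whatever $\nu$. Thus
\[\nu\big(\|r_j\|_\infty\geqslant\ell\big)\ \leqslant\ 2Ne^{-M^2/(64RJ^2)}\,.\]
Outside this event, $k_j$ and $\tilde k_j$ coincide, as do their derivatives. On this event, the integrands in \eqref{eq:L2} are bounded by $CNs_jM^2$ for both fields, by \eqref{eq:sup}. As $\sum_js_j\leqslant32$, replacing the $\tilde k_j$ by the $k_j$ changes the sums in \eqref{eq:L2} by at most $C\omega$. Finally, by \eqref{eq:sup} again, the terms with $j=J$ are bounded by $CNs_JM^2\lesssim\omega$.
\end{proof}

\section{Long-time convergence}\label{sec:long}

In view of Propositions~\ref{prop:diss} and~\ref{prop:split}, we have to bound $I$ and $\cM$ in terms of the dissipation.

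\subsection{Large scales}

\begin{prop}\label{prop:large}
We have $I+M\cW\lesssim MJ\cD+\omega$.
\end{prop}

\begin{proof}
Consider the regular function $w(x,\sigma,j,\varphi)=\sigma k_j(\varphi)(x)$. We drop the index $j$ from $k_j$ and $s_j$ when there is no ambiguity. Since $w$ is odd in $\sigma$, $\la\beta\rho w\ra=0$. Thus \eqref{eq:green} and \eqref{eq:u} give $\la u(\cL^*-\beta)w\ra+\la uw\ra_\partial=0$, that is,
\begin{equation}\label{eq:test}
\la\rho\,(\cL^*-\beta)w\ra+\la uw\ra_\partial\ =\ -\la(u-\rho)(\cL^*-\beta)w\ra\,.
\end{equation}
We use $2\sigma(-\sigma a)_+=\sigma|a|-a$ and $\frac12\na_{xy}\varphi=\varphi_x-\frac12(\varphi_x+\varphi_y)$ to compute
\begin{equation}\label{eq:Lw}
(\cL^*-\beta)w\ =\ Z-\sum_yc_{xy}b_{xy}\na_{xy}k-\sigma\kappa_x(2M+|\varphi_x|)\,k(x)\,,
\end{equation}
where
\[Z=-\partial_xk(x)+\varphi_x(Ak)(x)-\sigma\beta k(x)\,,\qquad b_{xy}=\frac{\varphi_x+\varphi_y}2+\sigma\Big(M+\frac{|\na_{xy}\varphi|}2\Big)\,.\]
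Note that $b_{xy}=b_{yx}$ and $|b_{xy}|\leqslant3M$. Write $\cN=\sum_j\cN_{s_j}(k_j)$.

\emph{The main term.} When \eqref{eq:Lw} is averaged over $\sigma$ and summed over $x$, the odd terms and the antisymmetric sum vanish, and only $\delta k$ remains. By \eqref{eq:L2},
\begin{equation}\label{eq:main}
\la\rho\,(\cL^*-\beta)w\ra\ =\ \sum_j\int\delta k_j\,\dd\nu\ \geqslant\ \frac I2-C\omega\,.
\end{equation}

\emph{The walls.} By definition,
\[\la uw\ra_\partial\ =\ \sum_{x,\tau}\int\Big(\bar v\,\tau\sum_jk_j(x)+\frac12\sum_j(v_j-\bar v)\,\tau k_j(x)\Big)\dd\Sigma_{x,\tau}\,.\]
On the face $\{\varphi_x=\tau M\}$, \eqref{eq:out} gives $\tau\sum_jk_j(x)\geqslant M/2$. Moreover $|k_j(x)|\leqslant4M$ and
\[|v_j-\bar v|\ \leqslant\ \frac{\bar v}{8(J+1)}+9(J+1)\big(\sqrt{v_j}-\sqrt{\bar v}\big)^2\,.\]
Therefore
\begin{equation}\label{eq:wall}
\la uw\ra_\partial\ \geqslant\ \frac M4\cW-CMJ\cD\,.
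\end{equation}
This is where the renewal of the label at a bounce is used: only the sum of the $k_j$ is known to point outwards.

\emph{The term $Z$.} By \eqref{eq:sup}, $|Z|\lesssim M\beta$, and by the definition of $\cN$, $\la\rho Z^2/\beta\ra\lesssim M\cN$. Since $|u-\rho|\leqslant g^2+2|g|\sqrt\rho$,
\begin{equation}\label{eq:Z}
|\la(u-\rho)Z\ra|\ \lesssim\ M\la\beta g^2\ra+\big(M\cN\la\beta g^2\ra\big)^{1/2}\ \lesssim\ M\cD+(M\cD\cN)^{1/2}\,.
\end{equation}

\emph{The two other terms of \eqref{eq:Lw}.} We symmetrize the first one in $(x,y)$ and the second one in $\sigma$. Since $\rho$ depends on neither $x$ nor $\sigma$, their contribution to the right-hand side of \eqref{eq:test} is at most
\[\frac{3M}2\Big\la\sum_yc_{xy}|u_y-u|\,|\na_{xy}k|+\kappa_x|u^\flat-u|\,|k(x)|\Big\ra\,.\]
We have $|u_y-u|\leqslant|g_y-g|(2\sqrt\rho+|g|+|g_y|)$, and similarly for $u^\flat$. Setting $\Gamma(x)=\sum_yc_{xy}(\na_{xy}k)^2+\kappa_xk(x)^2$, the Cauchy--Schwarz inequality bounds this contribution by
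\begin{equation}\label{eq:div}
CM\la\cG(g)\ra^{1/2}\la(\rho+g^2)\Gamma\ra^{1/2}\ \lesssim\ (M\cD)^{1/2}\big(\cN+\la g^2\Gamma\ra\big)^{1/2}\,.
\end{equation}
Here we used $\sum_x\Gamma(x)\leqslant2k\cdot Ak\leqslant s|k|^2+|Ak|^2/s$.

The term $\la g^2\Gamma\ra$ is handled by a Caccioppoli inequality. Fix $(\sigma,j,\varphi)$, and set $X=\sum_xg_x^2\Gamma(x)$ and $Q=\sum_{\{x,y\}}c_{xy}(\na_{xy}g)^2$. A summation by parts gives
\begin{multline*}
\sum_xg_x^2k_x(Ak)_x\ =\ \sum_x\kappa_xg_x^2k_x^2\\
+\sum_{\{x,y\}}c_{xy}\Big(\frac{g_x^2+g_y^2}2(\na_{xy}k)^2+\frac{k_x+k_y}2(g_x+g_y)\na_{xy}g\,\na_{xy}k\Big)\,.
\end{multline*}
Hence $X/2\leqslant\|k\|_\infty\|Ak\|_\infty\sum_xg_x^2+\|k\|_\infty(2QX)^{1/2}$. By \eqref{eq:sup}, this implies $X\lesssim M^2(s\sum_xg_x^2+Q)$. As $\beta=Ms$, integration yields $\la g^2\Gamma\ra\lesssim M\cD$.

\emph{Conclusion.} Inserting \eqref{eq:main}--\eqref{eq:div} in \eqref{eq:test}, and using $\cN\lesssim I+\omega$, we get
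\[I+M\cW\ \lesssim\ MJ\cD+\omega+\big(M\cD\,(I+\omega)\big)^{1/2}\,.\]
Young's inequality absorbs the last term.
\end{proof}

\subsection{Small scales}\label{sec:small}

We use the following special case of the entropy inequality of Ascolani, Lavenant and Zanella \cite{ALZ}. If $\gamma$ is a Gaussian measure on $\R^V$ whose inverse covariance has its spectrum in $[a,2a]$ for some $a>0$, then for every probability measure $\nu'$,
\begin{equation}\label{eq:ALZ}
\mathcal H(\nu'|\gamma)\ \leqslant\ 2\sum_x\int\mathcal H\big(\nu'(\cdot|\varphi_{-x})\,\big|\,\gamma(\cdot|\varphi_{-x})\big)\,\nu'(\dd\varphi)\,.
\end{equation}

\begin{prop}\label{prop:small}
We have $\cM\lesssim N\Delta+J\cW/M$.
\end{prop}

\begin{proof}
Write $Y_{M^2}(x)/M^2=O_x=\varphi_x+\zeta_x/M$, where the $\zeta_x$ are independent standard Gaussian variables. We apply \eqref{eq:ALZ} to $\pi_{M^2,Y_{M^2}}$, whose inverse covariance is $A+M^2$. Given $\varphi_{-x}$, the conditional law of $\varphi_x$ depends on the observation only through $O_x$. Denote it by $\nu^x$, $\pi^x$ or $\pi_M^x$ according to the prior. Since $\pi^x_M$ is $\pi^x$ conditioned on $[-M,M]$,
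\begin{equation}\label{eq:micro}
\cM\ \leqslant\ 2\sum_x\E\,\mathcal H(\nu^x|\pi_M^x)+2\sum_x\E\big(-\log\pi^x([-M,M])\big)\,.
\end{equation}
We shall use twice that the logarithm of the Lebesgue density of $\pi_M$ is $2M$-Lipschitz in each coordinate on $\B$.

\emph{The first sum.} For a finite measure $\lambda$, set $\mathrm{Ent}_\lambda(\rho)=\inf_{b>0}\int\br(\rho,b)\,\dd\lambda$. This quantity is homogeneous, non-decreasing and superadditive in $\lambda$. By reversibility,
\[\Delta\ =\ \int\mathrm{Ent}_{K(\varphi,\cdot)}(\rho)\,\pi_M(\dd\varphi)\,.\]
Let $\lambda_{x,\varphi}$ be the measure on the segment $\{\varphi'\in\B:\varphi'_{-x}=\varphi_{-x}\}$ with density $Me^{-19M|\varphi'_x-\varphi_x|}$. Keeping only the chains that start with label $0$ and end at their first event, we see that $K(\varphi,\cdot)\geqslant\frac4N\sum_x\lambda_{x,\varphi}$. Thus
\begin{equation}\label{eq:lines}
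\sum_x\int\mathrm{Ent}_{\lambda_{x,\varphi}}(\rho)\,\pi_M(\dd\varphi)\ \leqslant\ N\Delta\,.
\end{equation}
Now $\E\,\mathcal H(\nu^x|\pi^x_M)$ equals $\E\big(\Psi(\rho)-\Psi(\E(\rho|\varphi_{-x},O_x))\big)$ computed with $\varphi\sim\pi_M$. This can only increase if $O_x$ is replaced by the point $\hat O_x\in[-M,M]$ obtained from it by successive reflections at $\pm M$. For $t,o\in[-M,M]$, the preimages of $o$ form two arithmetic progressions with step $4M$, and all of them are at distance at least $|t-o|$ from $t$. Hence, given $\varphi_x=t$, the density of $\hat O_x$ at $o$ is at most $CMe^{-21M|t-o|}$. If $p$ is the conditional density of $\varphi_x$ given $\varphi_{-x}$ under $\pi_M$, the joint conditional density of $(\varphi_x,\hat O_x)$ is then at most
\[CM\,p(t)\,e^{-21M|t-o|}\ \leqslant\ C\,p(o)\,Me^{-19M|t-o|}\,.\]
It follows that $\E\,\mathcal H(\nu^x|\pi^x_M)\lesssim\int\mathrm{Ent}_{\lambda_{x,\varphi}}(\rho)\,\pi_M(\dd\varphi)$. By \eqref{eq:lines}, the first sum in \eqref{eq:micro} is at most $CN\Delta$.

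\emph{The second sum.} The measure $\pi^x$ is Gaussian, with variance $(A_{xx}+M^2)^{-1}$ and mean $\varphi_x+(M\zeta_x-(A\varphi)_x)/(A_{xx}+M^2)$. Take $\varphi_x$ as origin and $1/M$ as unit of length. Then its variance is in $[1/2,1]$ and its mean is at most $|\zeta_x|+2$ in absolute value. The interval $[-M,M]$ becomes an interval that contains $[0,1]$ or $[-1,0]$, and also contains $[-d_x,d_x]$ with $d_x=M(M-|\varphi_x|)$. Thus $-\log\pi^x([-M,M])$ is always at most $C(1+\zeta_x^2)$, and it is at most $4e^{-d_x^2/8}$ when $|\zeta_x|+2\leqslant d_x/2$. Averaging over $\zeta_x$,
\[\E\big(-\log\pi^x([-M,M])\big)\ \lesssim\ \int e^{-21d_x}\,\dd\nu\,.\]
On the other hand, for $\varphi$ on the face $\{\varphi_x=\tau M\}$, the chains that end at their first event give
\[(J+1)\,\bar v\ \geqslant\ v_0\ \geqslant\ \int_0^{2M}16M\,e^{-19Mt}\rho(\varphi-\tau te_x)\,\dd t\,.\]
We integrate this with respect to $\Sigma_{x,\tau}$ and compare the densities of $\pi_M$ at $\varphi$ and at $\varphi-\tau te_x$. This yields $(J+1)\cW\geqslant16M\sum_x\int e^{-21d_x}\dd\nu$, so the second sum in \eqref{eq:micro} is at most $CJ\cW/M$.
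\end{proof}

\subsection{Contraction of the entropy}

\begin{thm}\label{thm:entropy}
There is a universal constant $C$ such that, for every network as in Section~\ref{sec:target}, all $M\geqslant\max(4,\sqrt R)$ and $J\geqslant1$, every probability measure $\nu$ on $\B$ and all $t\in\N$,
\[\mathcal H(\nu K_J^t)\ \leqslant\ \exp\Big(-\frac t{CNM^2J^2}\Big)\mathcal H(\nu)+CJNM^2\Big(2^{-J}+Ne^{-M^2/(64RJ^2)}\Big)\,.\]
\end{thm}

\begin{proof}
Suppose first that $\rho$ is bounded above and away from zero. Propositions~\ref{prop:split}, \ref{prop:small}, \ref{prop:large} and~\ref{prop:diss} give, in this order,
\begin{align*}
\mathcal H(\nu)\ &\lesssim\ I+NM^2\Delta+JM\cW+\omega\\
&\lesssim\ NM^2\Delta+MJ^2\cD+J\omega\ \lesssim\ NM^2J^2\Delta+J\omega\,.
\end{align*}
With $\Theta=CNM^2J^2\geqslant1$, this reads
\[\mathcal H(\nu K)\ \leqslant\ \Big(1-\frac1\Theta\Big)\mathcal H(\nu)+\frac{CJ\omega}\Theta\,.\]
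For a general $\nu=\rho\pi_M$ with finite entropy, apply this inequality to the normalized densities proportional to $\min(\rho,i)+1/i$, and let $i\rightarrow\infty$. The right-hand side converges and the left-hand side is lower semi-continuous. Iterating the inequality concludes the proof.
\end{proof}

The spectral gap of $A$ does not appear in Theorem~\ref{thm:entropy}. The geometry of the network enters only through $R$.

\section{Computational complexity}\label{sec:cost}

\subsection{The cost of a chain}

\begin{prop}\label{prop:cost}
The expected number of events in one chain is at most $C2^J$ from any initial configuration. If the initial law $\nu$ has a bounded density with respect to $\pi_M$, it is at most
\[C\Big(J+2^J\big(\mathcal H(\nu)-\mathcal H(\nu K_J)\big)\Big)\,.\]
\end{prop}

\begin{proof}
The expected number of Poisson events is at most $19M\,\E(T)$. A bounce is either the first event of the chain, or comes right after a Poisson event, or comes a time $2M$ after the previous bounce. Since the last event is a Poisson event, the expected total number of events is at most $CM\,\E(T)$. The first claim follows from $\E(T)\leqslant1/\beta_J$.

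For the second one, we can suppose that $\rho$ is bounded away from zero, by approximation. Since $u\leqslant2\rho+2g^2$, Propositions~\ref{prop:rev} and~\ref{prop:diss} give
\[\E(T)\ \leqslant\ \frac{2N(J+1)+2\cD/\beta_J}{N\bar\beta}\ \lesssim\ \frac{J+2^J\Delta}M\,.\qedhere\]
\end{proof}

The same bounds hold for the number of proposals in a simulation by thinning at rate $19M$. The second one suggests increasing $J$ as the entropy decreases, so that long chains are only allowed once they are needed.

\subsection{Mixing time}

\begin{thm}\label{thm:mixing}
There are universal constants $C_0$ and $C$ such that the following holds for every network as in Section~\ref{sec:target}. Let $\varepsilon\in(0,1/2)$, $M\geqslant4$ and $L\in\N$ satisfy
\[L\geqslant C_0\log(NM/\varepsilon)\,,\qquad M^2\geqslant C_0RL^3\,,\]
and let $t=\lceil C_0NM^2L^2\rceil$. Then, for every initial configuration $\varphi\in[-M,M]^V$:
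\begin{enumerate}
\item After $(L+1)t$ chains with $J=L$, the law of the configuration is within $\varepsilon$ of $\pi$ in total variation.
\item The same is true after $t$ chains with $J=1$, followed by $t$ chains with each of the values $J=1,2,\dots,L$ in turn. The expected total number of events of this procedure is at most $CNM^2L^4$.
\end{enumerate}
In particular, $L$ can be taken of order $\log(NR/\varepsilon)$ and $M$ of order $\sqrt R\,L^{3/2}$, in which case the expected number of events is $\mathcal O(NR\log^7(NR/\varepsilon))$.
\end{thm}

\begin{proof}
For $C_0$ large enough, the assumptions imply that $\log(tM)\lesssim L\leqslant M^2$ and that, for all $J\leqslant L$,
\[Ne^{-M^2/(64RJ^2)}\leqslant2^{-L}\,,\qquad\pi(\B^c)\leqslant2Ne^{-M^2/(2R)}\leqslant2^{-L}\,,\qquad Ne^{-t/N}\leqslant2^{-L}\,.\]
By Theorem~\ref{thm:entropy}, they also imply that, for all $J\leqslant L$ and all $\nu$,
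\begin{equation}\label{eq:stage}
\mathcal H(\nu K_J^t)\ \leqslant\ \tfrac14\mathcal H(\nu)+CLNM^22^{-J}\,.
\end{equation}

\emph{The first $t$ chains make the entropy finite.} Fix $J\leqslant L$ and run $t$ chains from $\varphi$. Cut the trajectory into segments at its events, and number them chronologically. Let $\mathcal A$ be the event that every site is the starting point of some chain and that there are at most $q=C4^Lt$ segments. By Proposition~\ref{prop:cost} and Markov's inequality, $\mathbb P(\mathcal A^c)\leqslant2^{1-L}$.

Let $z_i$ be the height of the moving coordinate at the end of segment $i$. Conditionally on the past up to the beginning of this segment, the law of $z_i$, restricted to the event that the segment ends with a Poisson event, has Lebesgue density at most $19M$. Consequently, for fixed distinct indices $(i_x)_{x\in V}$, the law of $(z_{i_x})_{x\in V}$, restricted to the event that all these segments exist and end with Poisson events, has density at most $(19M)^N$.

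On $\mathcal A$, the final height at $x$ is $z_{i_x}$, where $i_x$ is the last segment during which $x$ is active. This segment ends with a Poisson event, because a bounce is followed by a segment at the same site. We sum over the at most $q^N$ possible values of $(i_x)_{x\in V}$. The law $\nu_0$ of the final configuration, conditioned on $\mathcal A$, thus has Lebesgue density at most $2(19Mq)^N$. The Lebesgue density of $\pi_M$ is at least $(2M)^{-N}e^{-NM^2}$. Hence $\nu_0$ has a bounded density with respect to $\pi_M$, and
\[\mathcal H(\nu_0)\ \lesssim\ N\big(M^2+\log(Mq)\big)\ \lesssim\ NM^2\,.\]

\emph{Convergence.} For $1\leqslant i\leqslant L$, let $\nu_i=\nu_{i-1}K_L^t$ in the first case and $\nu_i=\nu_{i-1}K_i^t$ in the second. In both cases, \eqref{eq:stage} gives by induction
\begin{equation}\label{eq:decay}
\mathcal H(\nu_i)\ \lesssim\ LNM^22^{-i}\,.
\end{equation}
By Pinsker's inequality, the distance between the law of the output and $\pi$ is at most
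\[\mathbb P(\mathcal A^c)+\sqrt{\mathcal H(\nu_L)/2}+\pi(\B^c)\ \lesssim\ \big(LNM^22^{-L}\big)^{1/2}\,,\]
and this is less than $\varepsilon$ if $C_0$ is large enough.

\emph{Number of events in the second case.} The first $t$ chains have at most $Ct$ events on average. Conditionally on $\mathcal A$, all the subsequent laws have bounded densities. We sum the second bound of Proposition~\ref{prop:cost} over the $t$ chains with $J=i$. The entropy differences telescope, so by \eqref{eq:decay} the expected number of events of these chains is at most
\[C\big(ti+2^i\mathcal H(\nu_{i-1})\big)\ \lesssim\ tL\,.\]
The event $\mathcal A^c$ contributes at most $2^{1-L}\cdot tL\cdot C2^L$, by the first bound of Proposition~\ref{prop:cost}. The total is at most $CtL^2$.
\end{proof}

\subsection{Examples and open questions}

For the box $\{1,\dots,n\}^d$ with zero boundary values, take $c_{xy}=1/(2d)$ for neighbours, and let $2d\kappa_x$ be the number of neighbours of $x$ outside the box. Then $A^{-1}$ is the Green function of the simple random walk killed at the boundary, and $R$ is of order $n$, $\log n$ or $1$ for $d=1$, $d=2$ and $d\geqslant3$ respectively. For fixed $\varepsilon$, Theorem~\ref{thm:mixing} gives
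\[\mathcal O(N^2\log^7N)\ \text{ if }d=1\,,\qquad\mathcal O(N\log^8N)\ \text{ if }d=2\,,\qquad\mathcal O(N\log^7N)\ \text{ if }d\geqslant3\]
events. The same bounds hold on the torus pinned at one site. They also hold uniformly over the addition of a bounded mass, and over all conductances between two positive constants, since such changes increase $R$ at most by a constant factor. No regularity of the conductances is required.

We have not tried to optimize the logarithms. Some condition on the initial heights is necessary. The chain moves at unit speed, so a configuration shifted by a large height $a$ needs a time of order $Na$ to come down. This agrees with the observation of \cite{LeiKrauth} that unfavourable initial states relax slowly.

Two questions are left open. The first is whether the walls can be removed when the initial configuration is flat. They provide the pointwise bounds on which Proposition~\ref{prop:large} rests, and we do not know how to prove that the unconstrained process stays at polylogarithmic height during the transient regime. The second concerns anharmonic interactions. The decomposition \eqref{eq:Lw} uses that the force along an edge is a difference of bounded heights, which is specific to the quadratic case.

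\end{document}
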